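\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sst}{\text{-}\mathrm{ss}}
\newcommand{\bdim}{\mathbf{dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
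\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\re}{Re}

\title[Algebraicity of vanishing cohomology]{Algebraicity of vanishing cohomology for the quiver Grassmannians of cluster monomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Laurent coefficients of a skew-symmetric quantum cluster monomial are the Betti numbers of vanishing cycle sheaves on quiver Grassmannians, which are in general singular. We prove, for every quiver and every pair of seeds, that the integral cohomology of these sheaves is torsion-free, is concentrated in even degrees, and is spanned by explicit algebraic cycles. More precisely, it is a group of cycles modulo numerical equivalence. This group does not depend on the potential, and its intersection form is unimodular. For an acyclic seed the corresponding algebraicity theorem is due to Cerulli Irelli, Esposito, Franzen and Reineke. Our proof uses neither Hodge theory nor the decomposition theorem.
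\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

By work of Caldero--Chapoton and Caldero--Keller \cite{CC,CK}, the expansion of a cluster monomial in an \emph{acyclic} seed is governed by the quiver Grassmannians of a rigid quiver representation. These varieties are smooth and projective, and Nakajima \cite{Nak} and Qin \cite{Qin} proved that their odd Betti numbers vanish. Cerulli Irelli, Esposito, Franzen and Reineke \cite{CEFR} found the geometric reason. Applying the method of Ellingsrud and Str{\o}mme \cite{ES} to the diagonal, they established property (S): the integral cohomology is even and torsion-free, and it coincides with the group of algebraic cycles modulo rational, or equivalently numerical, equivalence.

Most seeds are not acyclic, and most cluster algebras have no acyclic seed. In general one has to use Grassmannians of modules over Jacobian algebras \cite{DWZ2}. These can be singular and reducible, and their ordinary Betti numbers are not the quantum Laurent coefficients (Example~\ref{ex:triangle}). Following Kontsevich--Soibelman \cite{KoS} and Nagao \cite{Nag}, Efimov \cite{Ef} showed that the correct replacement is cohomology with coefficients in a sheaf of vanishing cycles. Its purity was conjectured by Kontsevich and Efimov, proved for graded potentials in \cite{DMSS}, and proved in general by Davison \cite{Da}. This gave the quantum version of the positivity theorem of \cite{LS,GHKK}. These proofs work with weights and rational coefficients, and they address neither torsion nor algebraic cycles. The purpose of this paper is to settle both questions for all seeds.

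We need some notation; details are in Section~\ref{sec:gen}. Let $Q$ be a finite quiver without loops or $2$-cycles, and let $W$ be a potential, that is, a finite linear combination of oriented cycles. A stability $\theta$, a dimension vector $\bd$ and a framing vector $\lambda$ determine three complex varieties
$$X\subseteq\cN\subseteq\cM .$$
Here $\cM=\cM^\theta_{\bd,\lambda}$ is the smooth moduli space of stable framed representations of $Q$, and $\cN$ is the projective subvariety of nilpotent ones. The variety $X$ consists of the critical points of $f=\operatorname{Tr}W$ that lie in $\cN$. We call $\theta$ \emph{reachable} if it comes from a sequence of mutations (Definition~\ref{def:reach}). In that case $X$ is the quiver Grassmannian attached to a coefficient of a cluster monomial, and every coefficient of every cluster monomial in every seed arises in this way \cite{Nag,Ef}. The situation of \cite{CEFR} is the one in which the sequence ends at an acyclic quiver.

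Let $\varphi\ZZ$ be the vanishing cycle complex of $f$. We write $A^k_\cN(\cM)$ for the Chow group of cycles on $\cN$ which have codimension $k$ in $\cM$. Since $f$ vanishes on $\cN$, there is a cycle map
$$\gamma\colon A^k_\cN(\cM)\longrightarrow H^{2k}(X,\varphi\ZZ).$$
Since $\cN$ is compact, two such cycles of complementary codimensions have an intersection number in $\cM$. A cycle on $\cN$ is \emph{numerically trivial} if its intersection number with every cycle on $\cN$ is zero.

\begin{thm}\label{thm:main}
Let $\theta$ be reachable. For all $\bd$ and $\lambda$ the following hold.
\begin{enumerate}
\item The group $H^*(X,\varphi\ZZ)$ is torsion-free and vanishes in odd degrees.
\item The cycle map $\gamma$ is surjective. In fact $H^*(X,\varphi\ZZ)$ is spanned by the flag classes of Section~\ref{sec:flags}.
\item The kernel of $\gamma$ consists of the numerically trivial cycles, and the intersection form on $A^*_\cN(\cM)/\ker\gamma$ is unimodular.
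\end{enumerate}
\end{thm}

Neither $\cM$ nor $\cN$ involves $W$, so the lattice in Theorem~\ref{thm:main} is independent of the potential. The hypothesis on $\theta$ cannot be dropped (Example~\ref{ex:elliptic}). Together with \cite{Ef,Da} the theorem gives the following.

\begin{cor}\label{cor:cluster}
Consider a quantum cluster monomial of a skew-symmetric quantum cluster algebra, expanded in an arbitrary seed. Up to a power of $q^{1/2}$, each Laurent coefficient equals $\sum_k b_kq^k$, where $b_k$ is the rank of the intersection pairing
$$A^k_\cN(\cM)\times A^{\dim\cM-k}_\cN(\cM)\longrightarrow\ZZ$$
on the corresponding moduli space. This rank does not drop modulo any prime.
\end{cor}

Two stronger statements have been conjectured. The authors of \cite{CEFR} expect that in the acyclic case $X$ has a decomposition into affine cells. Efimov \cite{Ef} expects that in general the matrix factorizations of $f$ admit a full exceptional collection. We do not prove either conjecture.

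Let us describe the proof. As in \cite{DM,Da}, we push all sheaves forward to the affine quotient of the representation variety before taking vanishing cycles. In place of the decomposition theorem we use the Euler class argument of Atiyah and Bott \cite{AB}. It splits these sheaves along Harder--Narasimhan strata over every field (Theorem~\ref{thm:split}). Surjectivity of the cycle map is inherited by direct summands, so it can be carried through a mutation in either direction, provided that it is known on the wall being crossed. The key step, Proposition~\ref{prop:ranktwo}, passes from the walls of one chamber to the walls of the next inside subcategories of rank two. It is modelled on the propagation of walls in scattering diagrams \cite{GHKK,Br}. Algebraicity modulo every prime then excludes both odd cohomology and torsion.

A related question is whether a whole critical cohomological Hall algebra is generated by its simple objects. It was raised in \cite{GGL}, and its answer is negative in general \cite{Da2}.

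\section{Generalities}\label{sec:gen}

\subsection{Representation varieties and stability}\label{sec:stab}
Let $Q$ be any finite quiver, with vertices $1,\dots,n$. The group $G_\bd=\prod_i GL_{d_i}(\CC)$ acts on the vector space $R_\bd$ of representations of dimension vector $\bd$. We put $|\bd|=\sum_i d_i$. Let $\pi\colon R_\bd\to Y_\bd$ be the affine quotient. The set $N_\bd=\pi^{-1}(0)$ consists of the nilpotent representations. Direct sums define a graded morphism $\oplus\colon Y_\bd\times Y_\be\to Y_{\bd+\be}$. The preimage of $0$ is $(0,0)$, so this morphism is finite.

A \emph{slope} is a quotient $\mu=\theta/\kappa$ of two real linear forms on $\ZZ^n$, where $\kappa$ is positive on non-zero dimension vectors. We use the following facts from \cite{Re}. The representations whose Harder--Narasimhan (HN) factors have dimension vectors $\bd^1,\dots,\bd^s$ form a smooth locally closed stratum
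\begin{equation}\label{eq:stratum}
\Sigma\cong G_\bd\times^PV^+ .
\end{equation}
Here $P$ is the group of block upper triangular matrices, and $V^+$ consists of the block upper triangular representations whose diagonal part lies in $V=\prod_jR^{\mu\sst}_{\bd^j}$. The strata can be ordered so that every initial union is open.

Let $R_\bd^{\theta<0}$, resp.\ $R_\bd^{\theta\le0}$, be the set of representations such that $\theta$ is negative, resp.\ non-positive, on all non-zero subrepresentations. A set of the form $R_\bd^{\theta<0}$ will be called a \emph{stability locus}. It is an open union of HN strata for the slope $\theta/|\cdot|$. For small $\varepsilon>0$ we have $R_\bd^{\theta\le0}=R_\bd^{\theta-\varepsilon|\cdot|<0}$. Hence $R_\bd^{\theta\le 0}$ is a stability locus, and so is $R_\bd^{\mu\sst}=R_\bd^{\theta-\mu(\bd)\kappa\le0}$.

\subsection{Framed moduli spaces}\label{sec:framed}
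Let $\lambda\in\ZZ^n_{\ge0}$. A framing of $E\in R_\bd$ is a tuple $u$ of linear maps $u_i\colon\CC^{\lambda_i}\to E_i$. The variety $\cM^\theta_{\bd,\lambda}$ parametrizes the isomorphism classes of pairs $(E,u)$ such that $E\in R_\bd^{\theta<0}$ and $\theta(E/E')\ge0$ for every subrepresentation $E'$ containing the image of $u$.

A small perturbation of $\theta$, which does not change these conditions, makes $\theta$ rational and non-zero on all $\be$ with $0\ne\be\le\bd$. Add to $Q$ a vertex $\infty$ with $\lambda_i$ arrows to $i$. Pairs $(E,u)$ are then representations of dimension vector $(\bd,1)$. Consider the slope $\mu(\be,r)=\theta(\be)/(|\be|+rL)$ with $L\gg0$. Every subquotient which involves $\infty$ has slope very close to zero. It follows that:
\begin{itemize}
\item the pairs parametrized by $\cM^\theta_{\bd,\lambda}$ are the semistable ones, and they are stable;
\item the pairs with $E\in R_\bd^{\theta<0}$ are those whose first HN factor involves $\infty$, so they form an open union of HN strata.
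\end{itemize}
By \cite{Ki}, $\cM^\theta_{\bd,\lambda}$ is smooth and the natural map $\pi\colon\cM^\theta_{\bd,\lambda}\to Y_\bd$ is projective. We put $\cN=\pi^{-1}(0)$.

\subsection{Quivers with potential and mutations}
From now on $Q$ has no loops or $2$-cycles, and $W$ is a potential. The function $f=\operatorname{Tr}W$ descends to $Y_\bd$, vanishes at $0$, and is additive under $\oplus$. The critical scheme $\Crit(f)\subseteq R_\bd$ is the scheme of representations annihilated by the cyclic derivatives of $W$. Let $\cA$ be the category of nilpotent representations with this property. Its objects of dimension vector $\bd$ form the variety $Z_\bd=N_\bd\cap\Crit(f)$.

The category $\cA$ is the heart of a bounded $t$-structure on a $3$-Calabi--Yau category $\cD$, the finite-dimensional derived category of the complete Ginzburg algebra \cite{KY}. A torsion pair $(\cT,\cF)$ in $\cA$ gives a tilted heart
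$$\cH=\{E\in\cD\mid H^{-1}(E)\in\cF,\ H^0(E)\in\cT,\ H^i(E)=0\text{ otherwise}\},$$
in which $(\cF[1],\cT)$ is a torsion pair.

A sequence of vertices $k_1,\dots,k_r$ is \emph{admissible} if none of the successive mutations $(Q_t,W_t)$ of $(Q,W)$, in the sense of \cite{DWZ1}, has a $2$-cycle. A given sequence is admissible for a general potential of sufficiently large degree \cite[Sec.~7]{DWZ1}. We use the following result of Keller--Yang and Nagao; see also \cite[Sec.~7]{Ke}.

\begin{thm}[\cite{KY,Nag}]\label{thm:hearts}
An admissible sequence determines torsion pairs $(\cT_t,\cF_t)$ in $\cA$, for $0\le t\le r$, with $\cF_0=0$. The tilted heart $\cH_t$ is equivalent to the category of nilpotent representations of $(Q_t,W_t)$. Its simple objects $L_{t,1},\dots,L_{t,n}$ satisfy, for $k=k_t$,
$$L_{t,k}=L_{t-1,k}[\pm1],\qquad [L_{t,j}]\in[L_{t-1,j}]+\ZZ\,[L_{t-1,k}]\quad(j\neq k).$$
\end{thm}

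The classes $[L_{t,i}]$ form a basis of $\ZZ^n$. Each $L_{t,i}$ lies in $\cT_t$ or in $\cF_t[1]$, and we denote by $S_{t,i}$ its shift lying in $\cA$. As $Q_t$ has no loops, $S_{t,i}$ is a rigid brick. Its dimension vector is primitive.

\begin{definition}\label{def:reach}
A linear form $\theta$ is \emph{reachable} if there is an admissible sequence such that, for all $\bd$, the points of $Z_\bd\cap R_\bd^{\theta<0}$ are the objects of $\cF_r$ of dimension vector $\bd$.
\end{definition}

Any $\theta$ which is positive on all the $[L_{r,i}]$ has this property. Indeed, it is positive on the non-zero objects of $\cT_r$ and negative on those of $\cF_r$.

\subsection{Lemmata on semistable subcategories}
For a linear form $\eta$, let $\cW_\eta$ be the category of those $E\in\cA$ such that $\eta(E)=0$ and $\eta\le0$ on all subrepresentations of $E$. It is an abelian subcategory closed under extensions.

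We say that $\cW_\eta$ is \emph{of Kronecker type} if it has exactly two simple objects $A$ and $B$, their dimension vectors extend to a basis of $\ZZ^n$, and
$$\Ext^1(A,A)=\Ext^1(B,B)=\Ext^1(A,B)=0 .$$
In that case every object is an extension $0\to A^a\to E\to B^b\to0$. Choose cocycles $\zeta_1,\dots,\zeta_m$ representing a basis of $\Ext^1(B,A)$. To linear maps $\xi_1,\dots,\xi_m\colon\CC^b\to\CC^a$ attach the extension with cocycle $\sum_l\zeta_l\otimes\xi_l$. This is an exact equivalence from the representations of the $m$-Kronecker quiver to $\cW_\eta$ (Ringel's simplification \cite{Ri}). The object $A$ is projective in $\cW_\eta$ and $B$ is injective.

\begin{lem}\label{lem:face}
Fix $t$ and omit it from the notation. Let $I\subseteq\{1,\dots,n\}$, and let $\cH_I\subseteq\cH$ be the Serre subcategory generated by the $L_i$ with $i\in I$. Suppose that $\eta(L_i)=0$ for $i\in I$ and $\eta(L_i)>0$ otherwise. Let $E\in\cA$ have torsion part $E'\in\cT$ and torsion-free quotient $E''\in\cF$.
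\begin{enumerate}
\item We have $\eta\le0$ on all subrepresentations of $E$ if and only if $E'\in\cH_I$.
\item We have $E\in\cW_\eta$ if and only if $E'$ and $E''[1]$ lie in $\cH_I$.
\item The category $\cW_\eta$ has $|I|$ simple objects. Their dimension vectors form a basis of the lattice spanned by the $[L_i]$, $i\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\eta$ is non-negative on $\cH$ and vanishes exactly on $\cH_I$. In particular $\eta\ge0$ on $\cT$ and $\eta\le0$ on $\cF$. This gives the ``only if'' part of (1). Conversely, let $\eta(E')=0$, and let $F\subseteq E$ have torsion part $F'$. Then $F'\subseteq E'$ and $E'/F'\in\cT$, so $\eta(F)\le\eta(F')\le\eta(E')=0$. This proves (1), and (2) follows.

By (2), $\cW_\eta$ is the tilt of $\cH_I$ at the torsion pair $(\cF[1]\cap\cH_I,\cT\cap\cH_I)$. Thus $\cW_\eta$ and $\cH_I$ are hearts of bounded $t$-structures on the same triangulated category, and they have the same Grothendieck group. Both are of finite length, whence (3).
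\end{proof}

\begin{lem}\label{lem:step}
Let $1\le t\le r$ and $k=k_t$.
\begin{enumerate}
\item There is a form $\eta$ with $\cW_\eta=\add S_{t-1,k}=\add S_{t,k}$ such that $\cF_{t-1}$ and $\cF_t$ are, in some order, the classes cut out by the loci $R_\bd^{\eta<0}$ and $R_\bd^{\eta\le0}$.
\item For each $j\ne k$ there is a form $\eta$ such that $\cW_\eta$ is of Kronecker type and contains $S_{t-1,j}$, $S_{t-1,k}$ and $S_{t,j}$.
\end{enumerate}
\end{lem}

\begin{proof}
If $k\in I$, then by Theorem~\ref{thm:hearts} the same $\eta$ satisfies the hypothesis of Lemma~\ref{lem:face} for $t-1$ and for $t$.

(1) Take $I=\{k\}$, so that $\cH_I=\add L_k$ and $\cW_\eta=\add S_k$. For one of the two indices we have $L_k\in\cT$. For this index $\eta$ is negative on the non-zero objects of $\cF$ and non-negative on $\cT$, so $\cF$ is cut out by $\eta<0$. For the other index $L_k\in\cF[1]$. Then $\cT\cap\cH_I=0$, and $\cF$ is cut out by $\eta\le0$ by Lemma~\ref{lem:face}(1).

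(2) Take $I=\{j,k\}$. The three bricks lie in $\cW_\eta$ by Lemma~\ref{lem:face}(2). Since $Q_t$ has no $2$-cycles, $\cH_I$ is the category of representations of a Kronecker quiver, possibly without arrows. Let $A,B$ be the two simple objects of $\cW_\eta$. By Lemma~\ref{lem:face}(2), each of them lies in $\cH_I$ or in $\cH_I[-1]$.

We first show that they are rigid. An object of $\cH_I$ lies in $\cT$ if and only if $|\cdot|$ is positive on the classes of all its non-zero subobjects. This is an open condition on Kronecker representations. Suppose that $A\in\cH_I$. Any object of $\cT\cap\cH_I$ of class $[A]$ lies in $\cW_\eta$, so it is isomorphic to $A$ by Lemma~\ref{lem:face}(3). Hence $A$ has an open orbit as a Kronecker representation, and it is rigid. If $A[1]\in\cH_I$, we argue in the same way with $\cF[1]$ and quotients. The same applies to $B$.

If $A$ and $B$ lie in the same shift of $\cH_I$, then $\cW_\eta$ equals this shift, because nested hearts coincide, and we are done. Otherwise we may assume that $A$ and $B'=B[1]$ lie in $\cH_I$. By the Calabi--Yau property,
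$$\Ext^1(A,B)=\Hom(A,B'),\qquad \Ext^1(B,A)=\Hom(B',A[2])\cong\Ext^1(A,B')^* .$$
Rigid indecomposable Kronecker representations are preprojective or preinjective, hence directing. So these two spaces are not both non-zero. After exchanging $A$ and $B$ if necessary, $\cW_\eta$ is of Kronecker type.
\end{proof}

\subsection{Vanishing cycles and property (A)}\label{sec:van}
For a coefficient ring $\Lambda$ and a regular function $f$ on a smooth variety we put
$$\varphi\Lambda=\bigl(R\Gamma_{\{\re f\ge0\}}\Lambda\bigr)\big|_{f^{-1}(0)} .$$
This is the vanishing cycle complex, normalized so that $\varphi\Lambda=\Lambda$ when $f=0$ \cite[Ch.~VIII]{KaS}. It is supported on the critical locus and commutes with smooth pull-back. For a non-degenerate quadratic form in $c$ variables its stalk at the origin is $\Lambda[-c]$. For a closed subset $N\subseteq f^{-1}(0)$, enlarging supports gives a morphism $R\Gamma_N\Lambda\to\varphi\Lambda$. The map $\gamma$ of the introduction is the cycle class with supports in $\cN$, followed by this morphism.

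\emph{Until Section~\ref{sec:integral}, $\Lambda$ is an arbitrary field.} We work with complexes on $Y_\bd$ which are bounded below and have constructible cohomology sheaves. Results on bounded complexes apply to them by truncation. For such a complex $K$ we have a natural map
$$\gamma_K\colon\ \sH_0(K):=H^*\bigl(R\Gamma_{\{0\}}K\bigr)_0\longrightarrow\sH_f(K):=H^*\bigl(R\Gamma_{\{\re f\ge0\}}K\bigr)_0 .$$
Let $C_\bd=H^*_{G_\bd,N_\bd}(R_\bd,\Lambda)$ be the equivariant cohomology with supports in $N_\bd$. For every $G_\bd$-stable open subset $Z'\subseteq Z_\bd$ we have a natural map of $H^*(BG_\bd)$-modules
$$\gamma_{Z'}\colon\ C_\bd\longrightarrow H^*_{G_\bd}(Z',\varphi\Lambda).$$

\begin{definition}
The complex $K$, resp.\ the set $Z'$, has \emph{property (A)} if $\gamma_K$, resp.\ $\gamma_{Z'}$, is surjective. A class of objects of $\cA$ has property (A) if, for every $\bd$, it defines an open subset of $Z_\bd$ with property (A).
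\end{definition}

The convolution of two complexes is $K*K'=\oplus_*(K\boxtimes K')$.

\begin{lem}\label{lem:formal}
Property (A) is invariant under shifts, and a finite direct sum has it if and only if every summand has it. If $K$ and $K'$ have (A), then so has $K*K'$. If $K*K'$ has (A) and $\sH_f(K')\neq0$, then $K$ has (A).
\end{lem}

\begin{proof}
The first sentence is clear. Massey's Thom--Sebastiani theorem \cite{Ma} says that the inclusion $\{\re f\ge0\}\times\{\re f\ge0\}\subseteq\{\re(f\boxplus f)\ge0\}$ induces an isomorphism from $\sH_f(K)\otimes\sH_f(K')$ to the vanishing cohomology of $K\boxtimes K'$ at $(0,0)$. The latter is $\sH_f(K*K')$, since $\oplus$ is finite and $\oplus^{-1}(0)=\{(0,0)\}$. The K\"unneth formula gives the corresponding statement for $\sH_0$. All the maps involved are external products and enlargements of supports, so $\gamma_{K*K'}=\gamma_K\otimes\gamma_{K'}$. The remaining claims follow.
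\end{proof}

\section{Decompositions induced by Harder--Narasimhan filtrations}

For a smooth $G_\bd$-stable subvariety $U\subseteq R_\bd$, let $K(U)$ be the derived direct image of the constant sheaf $\Lambda$ under $[U/G_\bd]\to Y_\bd$. The next theorem holds for an arbitrary finite quiver. For $\Lambda=\mathbb{Q}$ it is the wall-crossing isomorphism of \cite{DM}. The proof below is a relative form of the argument of \cite[Sec.~13]{AB}.

\begin{thm}\label{thm:split}
Let $\mu$ be a slope, and let $U'\subseteq U\subseteq R_\bd$ be open unions of HN strata. The restriction $K(U)\to K(U')$ is a split epimorphism, and
$$K(U)\cong\bigoplus_{\Sigma\subseteq U}K(R^{\mu\sst}_{\bd^1})*\cdots*K(R^{\mu\sst}_{\bd^s})\,[-2\operatorname{codim}\Sigma],$$
where $(\bd^1,\dots,\bd^s)$ is the type of the stratum $\Sigma$.
\end{thm}

\begin{proof}
Let $\Sigma$ be a stratum which is closed in $U$, and let $c$ be its codimension. We use the notation of \eqref{eq:stratum} and put $L=\prod_jG_{\bd^j}$. The projection $V^+\to V$ is a vector bundle through which $\pi$ factors, and $P/L$ is contractible. So $K:=K(\Sigma)$ is the direct image of $\Lambda$ under $[V/L]\to Y_\bd$. By the K\"unneth formula it is the convolution in the statement. We have a Gysin triangle
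$$K[-2c]\xrightarrow{\ g\ }K(U)\longrightarrow K(U\setminus\Sigma)\longrightarrow .$$
By induction on the number of strata it suffices to show that $g$ is a split monomorphism. The composite of $g$ with the restriction $K(U)\to K$ is multiplication by the Euler class $e$ of the normal bundle. We show that $e\colon K[-2c]\to K$ is a split monomorphism.

The central torus $D=(\CC^*)^s\subseteq L$ acts trivially on $V$. Multiplication $L\times D\to L$ gives a morphism $a\colon[V/L]\times BD\to[V/L]$ over $Y_\bd$, and hence a morphism
$$a^*\colon K\longrightarrow K\otimes\Lambda[z],\qquad \Lambda[z]=\Lambda[z_1,\dots,z_s]=H^*(BD).$$
This is a split monomorphism, because $a$ has a section. The weights of $D$ on the normal bundle have the form $z_j-z_i$ with $i\ne j$. Therefore $a^*e=p(z)+e'$, where $p$ is the product of these $c$ weights and $e'$ has degree less than $c$ in $z$. The polynomial $p$ is non-zero over every field.

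Choose a graded complement $\Gamma$ to $p\Lambda[z]$ in $\Lambda[z]$, and consider
$$(a^*e,\ \mathrm{incl})\colon\ \bigl(K\otimes\Lambda[z]\bigr)[-2c]\ \oplus\ K\otimes\Gamma\longrightarrow K\otimes\Lambda[z].$$
Filter both sides by the degree in $z$, shifted by $c$ on the first summand. The morphism respects the filtrations and is an isomorphism on the graded pieces. On each cohomology sheaf the filtrations are finite, since $K$ is bounded below. So the morphism is an isomorphism, and multiplication by $a^*e$ is a split monomorphism. Hence so is $a^*\circ e=(a^*e)\circ a^*$, and therefore so is $e$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $U\subseteq R_\bd$ be a stability locus. Then $\sH_f(K(U))=H^*_{G_\bd}(Z_\bd\cap U,\varphi\Lambda)$. Moreover, $K(U)$ has (A) if and only if $Z_\bd\cap U$ has (A).
\end{lem}

\begin{proof}
We approximate by proper maps, as in \cite{DM}. Write $U=R_\bd^{\theta<0}$ and let $\cM=\cM^\theta_{\bd,\lambda}$ with $\lambda=(l,\dots,l)$. Then $\cM$ is open in a vector bundle over $[U/G_\bd]$, and it contains all pairs for which every $u_i$ is surjective. So its complement has codimension greater than $l-|\bd|$ in each fibre. Consider the commutative square
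$$\begin{array}{ccc}
\sH_f(K(U))&\longrightarrow&H^*_{G_\bd}(Z_\bd\cap U,\varphi\Lambda)\\
\downarrow&&\downarrow\\
\sH_f(R\pi_*\Lambda_\cM)&\longrightarrow&H^*(X,\varphi\Lambda),
\end{array}$$
whose horizontal arrows are base change maps. In a fixed degree the vertical arrows are isomorphisms for $l\gg0$. The lower arrow is an isomorphism because $\cM\to Y_\bd$ is proper. This proves the first claim.

We have $C_\bd=\sH_0(K(R_\bd))$, and $\gamma_{Z_\bd\cap U}$ is the composite of the restriction $C_\bd\to\sH_0(K(U))$ with $\gamma_{K(U)}$. The restriction is surjective by Theorem~\ref{thm:split}. This proves the second claim.
\end{proof}

\begin{cor}\label{cor:wall}
Suppose that $\cW_\eta$ has (A). Then $Z_\bd\cap R_\bd^{\eta<0}$ has (A) for all $\bd$ if and only if $Z_\bd\cap R_\bd^{\eta\le0}$ has (A) for all $\bd$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:split} to the slope $\eta/|\cdot|$. The complex $K(R_\bd^{\eta<0})$ is a direct summand of $K(R_\bd^{\eta\le0})$. Up to a shift, each of the remaining summands is the convolution of some $K(R_\be^{\eta\le0})$, where $\eta(\be)=0$, with a summand of $K(R_{\bd-\be}^{\eta<0})$. Now use Lemmata~\ref{lem:formal} and~\ref{lem:compare}.
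\end{proof}

\section{Subcategories of rank two}

For a class $\cW$ of objects of $\cA$, let $Z_\bd(\cW)\subseteq Z_\bd$ be the corresponding subset.

\begin{lem}\label{lem:local}
Let $\cW$ be of Kronecker type, or let $\cW=\add S$ for a rigid brick $S$ with primitive dimension vector. Suppose that $Z'=Z_\bd(\cW)$ is non-empty.
\begin{enumerate}
\item The set $Z'$ is a smooth irreducible open subscheme of $\Crit(f)$.
\item Let $c$ be its codimension in $R_\bd$. Then $\varphi\Lambda|_{Z'}\cong\Lambda[-c]$ equivariantly.
\item Let $E\in Z'$. Then $Z'$ has (A) if and only if some class in $C_\bd$ has non-zero image in the stalk $H^*(\varphi\Lambda)_E$.
\end{enumerate}
\end{lem}

\begin{proof}
We treat the Kronecker case. The other case is the same argument with $A=S$ and $b=0$. Write $\bd=a\,\bdim A+b\,\bdim B$. Let $R$ be the space of representations $\CC^b\to\CC^a$ of the $m$-Kronecker quiver, and let $H=GL_a\times GL_b\subseteq G_\bd$. The equivalence with $\cW$ gives an injective morphism
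$$\psi\colon G_\bd\times^HR\longrightarrow\Crit(f)$$
with image $Z'$. The tangent space of $\Crit(f)$ at $E\in Z'$ has dimension
$$\dim G_\bd-\dim\End(E)+\dim\Ext^1(E,E)=\dim G_\bd-a^2-b^2+mab,$$
since $\cW$ is closed under extensions. This is the dimension of the source of $\psi$. So $\Crit(f)$ is smooth along $Z'$, and $\psi$ is an open immersion. This proves (1).

By the holomorphic Morse--Bott lemma, near each point of $Z'$ the function $f$ is a non-degenerate quadratic form in $c$ of the coordinates. So $\varphi\Lambda|_{Z'}$ is an equivariant local system of rank one placed in degree $c$. It is trivial, because $R$ is contractible and $H$ is connected. This proves (2).

It follows that $H^*_{G_\bd}(Z',\varphi\Lambda)\cong H^{*-c}(BH)$. The standard representation of $GL_{d_i}$ restricts to $A_i\otimes\CC^a\oplus B_i\otimes\CC^b$ on $H$. Since $\bdim A$ and $\bdim B$ extend to a basis of $\ZZ^n$, the classes of $\CC^a$ and $\CC^b$ are integer combinations of these restrictions. Taking Chern classes, we see that $H^*(BG_\bd)\to H^*(BH)$ is surjective. So $\gamma_{Z'}$ is surjective if and only if it is non-zero in degree $c$. In that degree its target maps isomorphically to the stalk at $E$. This proves (3).
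\end{proof}

The criterion in (3) refers only to the point $E$. So if $S$ is a rigid brick with primitive dimension vector in a category $\cW$ of Kronecker type, then for every $a\geq 1$
\begin{equation}\label{eq:transfer}
\text{the orbit of $S^a$ has (A)}\iff Z_{a\,\bdim S}(\cW)\text{ has (A).}
\end{equation}

\begin{prop}\label{prop:ranktwo}
Let $\cW=\cW_\eta$ be of Kronecker type. Let $S,S',S''\in\cW$ be rigid bricks with primitive dimension vectors, such that $\bdim S$ and $\bdim S'$ are linearly independent. If $\add S$ and $\add S'$ have (A), then so has $\add S''$.
\end{prop}

\begin{proof}
Choose a linear form $\zeta$ with $\zeta(A)>0>\zeta(B)$. Given $\bd$ with $\eta(\bd)=0$, consider the slopes $\mu_\pm=(\eta\pm\varepsilon\zeta)/|\cdot|$ for small $\varepsilon>0$. In dimension vectors $\le\bd$, their HN filtrations refine the one for $\eta/|\cdot|$. So $R_\bd^{\eta\le0}$ is the union of the $\mu_\pm$-strata with $\eta(\bd^j)=0$ for all $j$. For such a $\bd^j$, the set $Z_{\bd^j}\cap R_{\bd^j}^{\mu_\pm\sst}$ is the open subset of $Z_{\bd^j}(\cW)$ formed by the objects which are semistable in $\cW$ for the slope $\pm\zeta/|\cdot|$.

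\emph{Step 1: $\add A$ and $\add B$ have (A).} One of $S,S'$, say $S$, has $A$ as a composition factor in $\cW$, and therefore as a subobject. If $S\cong A$ there is nothing to prove. Otherwise $\Hom(S,A)=0$, since $A$ is simple and projective in $\cW$. Fix $a\ge1$, and put
$$\bd=a\,\bdim S,\qquad E=A^a\oplus(S/A)^a .$$
The powers of $A$ are the objects of $\cW$ of smallest $\mu_-$-slope, and $\Hom(S/A,A)=0$. So the last HN factor of $E$ for $\mu_-$ is $A^a$. Let $(\bd^1,\dots,\bd^s)$ be the HN type of $E$, and put $K_j=K(R_{\bd^j}^{\mu_-\sst})$.

By \eqref{eq:transfer} and Lemma~\ref{lem:compare}, $K(R_\bd^{\eta\le0})$ has (A). By Theorem~\ref{thm:split}, so has $K_1*\cdots*K_s$. Each $\sH_f(K_j)$ is the equivariant cohomology of $\varphi\Lambda$ on a non-empty open subset of $Z_{\bd^j}(\cW)$, so it is non-zero by Lemma~\ref{lem:local}(2). Lemma~\ref{lem:formal} now shows that $K_s$ has (A). By Lemma~\ref{lem:compare}, the orbit of $A^a$ has (A).

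The argument for $B$ is dual. If $S\not\cong B$ has $B$ as a quotient, one uses the representation $B^b\oplus\ker(S\to B)^b$, whose first HN factor for $\mu_-$ is $B^b$.

\emph{Step 2: $\cW$ has (A).} Every object of $\cW$ is an extension of a power of $B$ by a power of $A$. So these powers are the only $\mu_+$-semistable objects of $\cW$. Hence for $\eta(\bd^j)=0$ the set $Z_{\bd^j}\cap R_{\bd^j}^{\mu_+\sst}$ is either empty or one of the orbits treated in Step~1. In both cases $K(R_{\bd^j}^{\mu_+\sst})$ has (A). By Theorem~\ref{thm:split} and Lemma~\ref{lem:formal}, $K(R_\bd^{\eta\le0})$ has (A), and therefore so has $Z_\bd(\cW)$.

The proposition follows from Step~2 and \eqref{eq:transfer} applied to $S''$.
\end{proof}

\begin{thm}\label{thm:torsionfree}
For an admissible sequence and for every $t$, the classes $\cF_t$ and $\add S_{t,i}$, $1\le i\le n$, have (A).
\end{thm}

\begin{proof}
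We use induction on $t$. For $t=0$ the only non-empty sets to be considered have $R_\bd$ equal to a point, and there the cycle map is the identity. Let $t\ge1$ and $k=k_t$. We have $S_{t,k}=S_{t-1,k}$. For $j\ne k$, the class $\add S_{t,j}$ has (A) by Lemma~\ref{lem:step}(2) and Proposition~\ref{prop:ranktwo}. The class $\cF_t$ has (A) by Lemma~\ref{lem:step}(1) and Corollary~\ref{cor:wall}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Flag classes}\label{sec:flags}
Let $\underline{\bd}=(\bd^1,\dots,\bd^s)$ be a sequence of non-zero dimension vectors with sum $\bd$. A \emph{lowering flag} of type $\underline{\bd}$ in $E$ is a chain $0=F_0\subset\dots\subset F_s=E$ with $\bdim F_j/F_{j-1}=\bd^j$, such that every arrow maps $F_j$ into $F_{j-1}$. The pairs $(E,F_\bullet)$ form a homogeneous vector bundle $\widetilde N_{\underline{\bd}}$ over a flag variety, with a proper map to $N_\bd$. In the same way, the points of $\cM$ equipped with a lowering flag form a smooth projective variety $\widetilde\cN_{\underline{\bd}}$ mapping to $\cN$.

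A \emph{flag class} is the push-forward, along one of these maps, of a monomial in the Chern classes of the bundles $(F_j/F_{j-1})_i$. We obtain flag classes in $C_\bd$ and in $A^*_\cN(\cM)$. Pull-back along the smooth morphism $\cM\to[R_\bd/G_\bd]$ takes the former to the cycle classes of the latter.

\begin{lem}\label{lem:flags}
The flag classes span $C_\bd$.
\end{lem}

\begin{proof}
Stratify $N_\bd$ by the type of the socle series, and let $N_{\underline{\bd}}$ be the stratum of type $\underline{\bd}$. Any lowering flag satisfies $F_j\subseteq\operatorname{soc}_jE$. So $\widetilde N_{\underline{\bd}}\to N_\bd$ is an isomorphism over $N_{\underline{\bd}}$, and the rest of its image lies in strata with larger socle series. The dimension vectors of the $\operatorname{soc}_jE$ are upper semicontinuous. By the exact sequences for cohomology with supports, it therefore suffices to show that $H^*_{G_\bd}(N_{\underline{\bd}})$ is generated by the Chern classes of the layers.

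A lowering flag is the socle series if and only if the maps
$$(F_j/F_{j-1})_i\longrightarrow\bigoplus_{i\to i'}(F_{j-1}/F_{j-2})_{i'}\qquad(j\ge2)$$
are all injective. Hence $[N_{\underline{\bd}}/G_\bd]$ is homotopy equivalent to a tower of Grassmann bundles over $BG_{\bd^1}$, whose tautological subbundles are the higher layers. The claim follows.
\end{proof}

\begin{prop}\label{prop:field}
If $\theta$ is reachable, then $H^*(X,\varphi\Lambda)$ is spanned by flag classes for every field $\Lambda$.
\end{prop}

\begin{proof}
Let $U=R_\bd^{\theta<0}$. By Theorem~\ref{thm:torsionfree} and Lemma~\ref{lem:compare}, the map $C_\bd\to\sH_f(K(U))$ is surjective.

Now apply Theorem~\ref{thm:split} to the framed quiver and to the two open unions of strata described in Section~\ref{sec:framed}. The larger one is a vector bundle over $U$. The group is the product of $G_\bd$ and the scalars, which act trivially. So the theorem says that $K(U)\to R\pi_*\Lambda_\cM$ is a split epimorphism after tensoring with $H^*(B\CC^*)$. Consequently
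$$\sH_f(K(U))\longrightarrow\sH_f(R\pi_*\Lambda_\cM)=H^*(X,\varphi\Lambda)$$
is surjective. We conclude by Lemma~\ref{lem:flags}.
\end{proof}

\subsection{Proof of parts (1) and (2)}\label{sec:integral}
The groups $H^i(X,\varphi\ZZ)$ are finitely generated, and $\varphi\,\mathbb{F}_p$ is the cone of multiplication by $p$ on $\varphi\ZZ$. Flag classes have even degree, so $H^*(X,\varphi\,\mathbb{F}_p)$ is even by Proposition~\ref{prop:field}. Thus, for every prime $p$, multiplication by $p$ is surjective on the odd integral groups and injective on the even ones. This proves (1).

It also shows that $H^*(X,\varphi\ZZ)/p=H^*(X,\varphi\,\mathbb{F}_p)$. So the flag classes span $H^*(X,\varphi\ZZ)$ modulo every prime, and hence they span it. This proves (2). \qed

\subsection{Proof of part (3)}
\begin{lem}\label{lem:isolated}
If $\theta$ is reachable, then $X$ is a union of connected components of the critical locus of $f$ on $\cM$.
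\end{lem}

\begin{proof}
By Lemmata~\ref{lem:face} and~\ref{lem:step}, every object of $\cF_t$ is an extension of an object of $\cF_{t-1}$ by a power of $S_{t,k_t}$. By induction there is an $\ell$ such that all paths of length $\ell$ annihilate all objects of $\cF_r$.

Consider a smooth irreducible curve mapping to the critical locus, with a point that maps into $X$. Completing at this point gives a representation $E$ over $\CC[[s]]$ which satisfies the relations of $W$ and has $E/sE\in\cF_r$. Each $E/s^mE$ is an iterated extension of copies of $E/sE$, so it lies in $\cF_r$. Hence all paths of length $\ell$ annihilate $E$, and the whole curve maps into $X$. So every irreducible component of the critical locus which meets $X$ is contained in $X$.
\end{proof}

Embed $Y_\bd$ in an affine space so that $0$ is the origin. Let $\rho=\|\pi\|^2$, a proper function on $\cM$ with zero set $\cN$. For small $\varepsilon>0$, the set $T=\{\rho\le\varepsilon\}$ is a compact oriented manifold with boundary. By Lemma~\ref{lem:isolated} we may assume that $f$ has no critical points on $T\setminus\cN$. The function $\rho$ has only finitely many critical values on the smooth hypersurface $\{\re f=0\}\setminus\Crit(f)$. So for small $\varepsilon$ the sets
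$$\partial^\pm T=\partial T\cap\{\pm\re f\ge0\}$$
are compact manifolds with a common boundary.

By semialgebraic triviality \cite[Th.~9.3.2]{BCR}, the function $\rho$ is a trivial fibration over $(0,\varepsilon]$, compatibly with the sign of $\re f$. Therefore
$$H^*_\cN(\cM,\ZZ)=H^*(T,\partial T),\qquad H^*(X,\varphi\ZZ)=H^*(T,T\cap\{\re f<0\})=H^*(T,\partial^-T).$$
Under these identifications $\gamma$ is the cycle class followed by the natural map $H^*(T,\partial T)\to H^*(T,\partial^-T)$.

The proofs of (1) and (2) apply equally to $-f$, which has the same critical scheme and the same category $\cA$. So $H^*(T,\partial^+T)$ is also torsion-free, and the cycle map $\gamma'\colon A^*_\cN(\cM)\to H^*(T,\partial^+T)$ is also surjective. By Lefschetz duality \cite[Th.~3.43]{Ha}, the cup product
$$H^*(T,\partial^-T)\times H^*(T,\partial^+T)\longrightarrow H^*(T,\partial T)\longrightarrow\ZZ$$
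is a perfect pairing. Its value on $(\gamma(x),\gamma'(y))$ is the intersection number $x\cdot y$. As $\gamma$ and $\gamma'$ are surjective, each of their kernels is the group of numerically trivial cycles. The form induced on the quotient is this perfect pairing. \qed

\section{Quantum cluster monomials}

\subsection{Proof of Corollary~\ref{cor:cluster}}
Let the cluster monomial have exponent vector $\lambda$ in a quantum seed \cite{BZ} with quiver $Q$, frozen vertices included. Let $k_1,\dots,k_r$ lead to the seed in which it is to be expanded. Choose $W$ so that this sequence is admissible.

The main theorem of \cite{Ef} writes the expansion as a sum over dimension vectors $\bd$. Up to duality and a Tate twist, the coefficient indexed by $\bd$ is the class of the monodromic mixed Hodge structure $H^*(X,\varphi\,\mathbb{Q})$, where $X\subseteq\cM^\theta_{\bd,\lambda}$. By \cite{Da} this structure is pure. So the coefficient is its Poincar\'e polynomial, up to a power of $q^{1/2}$.

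The stability used in \cite{Ef} is reachable. Indeed, it cuts out the torsion pair in $\cA$ whose tilt is the heart of the other seed. The classes of the simple objects of this heart are given by the inverse of the $C$-matrix of the reversed sequence. By tropical duality \cite[Th.~1.2]{NZ} they are the classes $[L_{r,i}]$. These classes determine the torsion pair, by the remark after Definition~\ref{def:reach}.

By Theorem~\ref{thm:main}, the rank of $H^{2k}(X,\varphi\ZZ)$ is $b_k$ and the odd groups vanish. Modulo its kernel the intersection pairing is unimodular, so its rank is the same over every field. \qed

\subsection{Two examples}
\begin{ex}\label{ex:triangle}
Let $Q$ be the oriented triangle with arrows $a\colon1\to2$, $b\colon2\to3$, $c\colon3\to1$, and let $W=cba$. The form $\theta=-|\cdot|$ is reachable, because $Q$ has a maximal green sequence. Take $\bd=\lambda=(1,1,1)$. Then $\cM$ is a toric threefold, and $\cN$ is the union of the compact divisors $D_a,D_b,D_c$ on which the arrows vanish.

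The Grassmannian $X$ consists of three projective lines $C_a,C_b,C_c$ through one point, where $C_a=D_b\cap D_c$ and so on. Its ordinary Poincar\'e polynomial is $1+3q$. The intersection numbers of $C_a$ with $D_a,D_b,D_c$ are $1,-1,0$, and the others follow by cyclic symmetry. Thus
$$H^2(X,\varphi\ZZ)=\ZZ^3/\ZZ(D_a+D_b+D_c),$$
the group $H^4(X,\varphi\ZZ)$ is its dual, and all other groups vanish. The quantum Laurent coefficient is $2(q^{1/2}+q^{-1/2})$. In particular $\gamma$ has a kernel, in contrast with the cycle map of \cite{CEFR}.
\end{ex}

\begin{ex}\label{ex:elliptic}
Replace each arrow of the triangle by three parallel arrows, and let $W$ be a general cubic potential. Take $\theta=-|\cdot|$, $\bd=(1,1,1)$ and $\lambda=(1,0,0)$. Then $\cM$ is the total space of $\mathcal{O}(-1,-1)^{3}$ over $\PP^2\times\PP^2$. We have $f=c_1s_1+c_2s_2+c_3s_3$, where the $c_k$ are the fibre coordinates and the $s_k$ are general forms of bidegree $(1,1)$. The critical scheme is the elliptic curve $s_1=s_2=s_3=0$ in the zero section. The Hessian is hyperbolic, so $\varphi\ZZ=\ZZ[-6]$ on this curve and there is odd cohomology. Hence Theorem~\ref{thm:main} does not extend to arbitrary stabilities.
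\end{ex}

\end{document}
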